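\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem{fct}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{alg}{Algorithm}
\newcommand{\eps}{\epsilon}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Part}{\mathsf{Part}}
\newcommand{\Tr}{\mathrm{Tr}}

\title{A Partition Oracle with Optimal Dependence on $\eps$\\
for Graphs with an Excluded Minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{partition oracle} gives local access to a partition of a bounded-degree
graph $G=(V,E)$ into small connected parts. If $G$ excludes a fixed minor $H$,
then at most $\eps|V|$ edges should run between parts. Levi and Ron gave an
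oracle whose query complexity is quasi-polynomial in $1/\eps$, and Kumar,
Seshadhri and Stolman reduced this to a polynomial of large degree.
We determine the exact order of growth in $1/\eps$, for every $H$.
On graphs of degree at most $d$, our oracle makes $d^{O(1)}/\eps^2$ queries in
the worst case, and $d^{O(1)}/\eps$ queries if $H$ is planar. There are no
logarithmic factors. For fixed $d\ge4$ these bounds are optimal up to a
constant factor, unless $H$ is a disjoint union of paths, in which case the
complexity does not depend on $\eps$. The running time exceeds the query bound
only by a factor polylogarithmic in $1/\eps$.
\end{abstract}

\section{Introduction}

Many questions about planar graphs become easy once the graph has been cut into
small pieces, and such a cut is always cheap. In any bounded-degree graph with
an excluded minor, one can delete $\eps|V|$ edges and leave components of
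$O(1/\eps^2)$ vertices~\cite{AST90}. A sublinear-time algorithm cannot compute
this partition, but it often needs to see only a few of the parts. This is so
in testing planarity, and in approximating quantities such as the size of a
minimum vertex cover under the promise that the graph is planar.

Benjamini, Schramm and Shapira~\cite{BSS08} showed that every minor-closed
property of bounded-degree graphs can be tested with a number of queries
independent of $|V|$. Hassidim, Kelner, Nguyen and Onak~\cite{HKNO09} then
introduced \emph{partition oracles}. Given a vertex, such an oracle explores
the graph around it and returns its part in one fixed partition. For graphs of
degree at most $d$ with an excluded minor, their oracle makes
$d^{\poly(1/\eps)}$ queries. Levi and Ron~\cite{LR13} improved this to
$(d/\eps)^{O(\log(1/\eps))}$. Kumar, Seshadhri and Stolman~\cite{KSS21}
obtained a polynomial bound, which Holm and T\v{e}tek~\cite{HT22} put at
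$O(d^{685}/\eps^{30650})$.

The evident lower bound comes from the size of the answer: in a grid, some part
must have $\Omega(1/\eps^2)$ vertices. It is natural to ask whether an oracle
can make do with a constant times this number of queries.

\subsection{Our Contribution}

We show that it can (Theorem~\ref{thm:main} and Proposition~\ref{prop:lower}).
For every fixed $H$ and $d\ge4$, the query complexity of partition oracles for
$H$-minor free graphs is
\[
\begin{cases}
\Theta(1/\eps^2)&\text{if $H$ is not planar,}\\
\Theta(1/\eps)&\text{if $H$ is planar but not a disjoint union of paths,}\\
\Theta(1)&\text{if $H$ is a disjoint union of paths.}
\end{cases}
\]
The upper bounds hold for every call and every outcome of the coins, and the
running time is optimal up to a factor polylogarithmic in $1/\eps$. The
dependence on $d$ is polynomial, with a large exponent that depends on $H$.
We do not determine the optimal dependence on $d$.

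\paragraph{Implications.}
The oracle can be substituted into the reductions of~\cite{HKNO09}. For
example, it gives a planarity tester with $d^{O(1)}/\eps^3$ queries
(Section~\ref{sec:app}).

\paragraph{Techniques.}
As in~\cite{LR13}, the oracle emulates a global algorithm that repeatedly
merges parts and breaks them along separators. We make three changes.

First, breaking is used to improve the cut. An iteration multiplies the size of
the parts by about $r^2$, for a parameter $r$, and should divide the number of
cut edges by $r$. Merging alone misses this target by a factor that would
compound over the iterations. We therefore break every part into smaller
\emph{atoms}, along separators of the input graph, before merging. The
inherited cut is then a small share of the total, and the loss does not compound.

Second, a part consults only a bounded number of its neighbors, found by
sampling cut edges. This makes the number of recursive calls polynomial in
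$1/\eps$, though with a large exponent.

Third, we count the distinct vertices visited rather than the calls. Every
recursive call has a budget proportional to the size of the parts at its level,
and a part that exceeds the budget sits out that iteration. The worst-case
bound is then immediate, and the main task is to show that few parts sit out.
For this we represent each recursive call by a short walk among the parts of
the top level. Edge weights maintained by the algorithm ensure that the calls
made $s$ levels down whose walks are nonempty have total budget exponentially
small in $s$. The calls of the first few levels typically stay within a bounded
number of top-level parts, by a bound on weak coloring numbers.

\subsection{Other Related Work}

Edelman et al.~\cite{EHNO11} gave a polynomial partition oracle for graphs of
bounded treewidth, which is the case of planar $H$. A polynomial tester for
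minor-closed properties~\cite{KSS19} preceded the oracle of~\cite{KSS21}.
Recently, Kumar, Lahiri and Seshadhri~\cite{KLS26} reduced the amount of
randomness that a polynomial oracle needs.

Our two subroutines draw on known ideas. Lemma~\ref{lem:divide} is a connected
variant of Frederickson's divisions~\cite{Fre87}. It builds a spanning tree of
low congestion from recursive cuts, as in Kolman~\cite{Kol24}, and controls
degrees in the spirit of Win~\cite{Win89}. Lemma~\ref{lem:cluster} is a purely
local form of the polynomial oracle of~\cite{KSS21}, from which we take the use
of truncated random walks and their symmetry. We prove it by the entropy method
of Benjamini et al.~\cite{BDKY15} and Broder's min-wise hashing~\cite{Bro97}.

\section{Preliminaries}

The input is a simple graph $G=(V,E)$ with $n$ vertices and degree at most $d$,
where $d\ge2$. A query asks for the $i$th neighbor of a vertex. Vertex names are
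ordered and can be compared in unit time. Logarithms are to base 2.

For $A\subseteq V$, let $\partial A$ be the set of edges with exactly one
endpoint in $A$. A function on vertices or edges is extended to sets by
summation. Given a partition $\calP$ of $V$ into connected parts, a \emph{cut
edge} is an edge between two parts, and $G/\calP$ is the graph obtained by
contracting every part. A \emph{walk} in $G/\calP$ specifies a cut edge of $G$
for each of its steps. A part $A$ is \emph{open} if $\partial A\ne\emptyset$.

\begin{defn}[\cite{HKNO09}]
An \emph{$(\eps,k)$-partition} of $G$ has connected parts of size at most $k$,
and at most $\eps n$ cut edges. An \emph{$(\eps,k)$-partition oracle} for a
class of graphs is a randomized algorithm that, given $v\in V$ and query access
to $G$, returns the part containing $v$ in a partition determined by $G$ and
the coins. For every $G$ the parts must be connected and of size at most $k$.
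If $G$ is in the class, the partition must be an $(\eps,k)$-partition with
probability at least $9/10$.
\end{defn}

Fix a graph $H$. Let $h=\max\{4,|V(H)|\}$, and let
\[
\alpha=0\ \text{ if $H$ is planar},\qquad \alpha=1\ \text{ otherwise}.
\]
The constants in $O(\cdot)$ depend only on $H$. We use the following results.

\begin{fct}\label{fct:sep}
Let $F$ be an $H$-minor free graph with $N$ vertices.
\begin{enumerate}
\item $F$ has $O(N)$ edges~\cite{Mad67}.
\item If $\alpha=0$, then $F$ has a tree decomposition of width
$O(1)$~\cite{RS86}, which can be found in linear time~\cite{Bod96}.
\item There is a set of $O(N^{\alpha/2})$ vertices whose removal leaves
components of size at most $N/2$, and it can be found in linear time.
\end{enumerate}
\end{fct}
For $\alpha=0$, the set in Item~3 is a bag of the decomposition. For
$\alpha=1$, it is obtained by applying twice the linear-time algorithm of
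Bonnet et al.~\cite{BKLLM26}, which leaves components of size at most $2N/3$.

\begin{cor}\label{cor:break}
For every $M\ge1$, one can find in time $O(N\log 2N)$ a set of
$O(N/M^{1-\alpha/2})$ vertices of $F$ whose removal leaves components of size
at most $M$.
\end{cor}
\begin{proof}
Apply Item~3 recursively to components larger than $M$. The components
encountered with size in $(2^iM,2^{i+1}M]$ are disjoint, so they contribute
$O(N/(2^iM)^{1-\alpha/2})$ vertices. Sum over $i\ge0$.
\end{proof}

Given an order on the vertices, $z$ is \emph{weakly $\rho$-reachable} from $x$
if $z$ is the least vertex on some path of length at most $\rho$ from $x$ to $z$.

\begin{fct}[van den Heuvel et al.~\cite{HOQRS17}]\label{fct:wcol}
For $h\ge4$ and $\rho\ge1$, every $K_h$-minor free graph has an order in which
at most $\binom{\rho+h-2}{h-2}(h-3)(2\rho+1)$ vertices are weakly
$\rho$-reachable from any one vertex.
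\end{fct}

\begin{cor}\label{cor:hubs}
Let $F$ be $H$-minor free with $N$ vertices, let $\rho$ be sufficiently large,
and let $\omega=\rho^h$. For every $L\ge1$ there is a set of at most
$\omega N/L$ vertices, called \emph{hubs}, after whose removal every ball of
radius $\rho$ has at most $\omega L$ vertices.
\end{cor}
\begin{proof}
The bound in Fact~\ref{fct:wcol} is at most $\omega$. Call $z$ a hub if it is
weakly $\rho$-reachable from more than $L$ vertices. There are at most
$\omega N/L$ hubs. If a path of length at most $\rho$ from $x$ to $y$ avoids
the hubs, its least vertex $z$ is weakly reachable from both ends. Given $x$,
there are at most $\omega$ choices for $z$, and then at most $L$ for $y$.
\end{proof}

\section{A Global Partitioning Algorithm}\label{sec:global}

We first develop the two subroutines of the global algorithm, and then describe
and analyze the algorithm itself.

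\subsection{Dividing a graph into few connected pieces}

\begin{clm}\label{clm:tree}
Let $T$ be a forest of degree at most $D$, where $D\ge2$, with vertex loads
$z(v)\in[0,1]$. One can delete at most $z(V(T))$ edges so that every remaining
tree has load at most $3D$ and is incident to at most $3D$ deleted edges.
\end{clm}
\begin{proof}
Root each tree and work upwards. Let $a(v)$ be $z(v)$ plus the amounts passed
up by the children of $v$. A non-root vertex with $a(v)<2$ passes up $a(v)$.
One with $a(v)\ge2$ deletes the edge to its parent and passes up 1. Thus
$a(v)\le2D+1$. At the top vertex of a remaining tree, $a$ equals the load of
that tree plus the number of deleted edges hanging from it. This gives both
bounds of $3D$. If $x$ edges are deleted, summing over their lower endpoints
gives $2x\le z(V(T))+x$.
\end{proof}

\begin{lem}\label{lem:divide}
Let $F$ be an $H$-minor free graph with $N$ vertices and nonnegative edge
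weights, whose sum at each vertex is at most $p$. Let $T_0$ be a spanning
forest of $F$ with $t$ trees, let $y:V(F)\to[0,1]$, and let $M\ge1$, $D\ge2$.
Assume that either $F$ has degree at most $D$, or $\alpha=1$ and $T_0$ has
degree at most $D-1-\log N$. In time $N\log^{O(1)}(2N)$ one can find a
partition of $V(F)$ into connected pieces, and a set $X$ of edges forming a
forest on the pieces, such that:
\begin{enumerate}
\item Pieces that meet the same tree of $T_0$ are connected through $X$.
\item There are at most $t+|X|$ pieces, and
$|X|=O\big(D\,(y(V(F))+N/M+t-1)\big)$.
\item Each piece $U$ has $|U|=O(DM)$ and $y(U)=O(D)$, and is incident to $O(D)$
edges of $X$. The edges leaving $U$ have total weight $O(pD^2M^{\alpha/2})$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose first that $\alpha=1$. To \emph{join} a spanning forest of an induced
subgraph, scan the edges of that subgraph. Add an edge if it connects two
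different current trees and neither endpoint has gained an edge in this scan.
Each degree grows by at most 1. If there were $t'$ trees, then at most
$2(t'-1)$ vertices gain an edge, and every edge still running between different
trees has such an endpoint. Hence those edges weigh at most $2p(t'-1)$.

Join $T_0$, and process each resulting tree recursively as follows. Let $T_U$
be the tree and $U$ its vertex set, with $|U|\ge2$. Take a separator $S$ of
$F[U]$ from Fact~\ref{fct:sep}. The forest $T_U-S$ has at most $D|S|$ trees.
Join it within $F[U\setminus S]$. The \emph{children} of $U$ are the resulting
trees and the single vertices of $S$, and each has at most $|U|/2$ vertices.
The edges between different children are \emph{separated at $U$}, and they
weigh $O(pD\sqrt{|U|})$. The recursion returns a spanning tree of each child.
Connect these by edges of $T_U$, and return the resulting spanning tree of $U$.

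Let $T$ be the final forest. A vertex takes part in at most $1+\log N$ joins,
so $T$ and all the trees $T_U$ have degree at most $D$. Let $E_0$ consist of
the edges between different trees of $T$ and the edges separated at sets larger
than $M$. Summing as in Corollary~\ref{cor:break}, $E_0$ weighs
$O(p(t-1)+pDN/\sqrt M)$. If an edge is separated at $U$, the path in $T$ between
its endpoints stays in $U$. The sets $U$ that contain a given edge $f$ of $T$
form a chain whose sizes at least halve at each step. Therefore the edges
outside $E_0$ whose paths use $f$ weigh $O(pD\sqrt M)$.

Apply Claim~\ref{clm:tree} to $T$ with
\[
z(v)=\frac13\Big(y(v)+\frac1M+
\frac{\text{weight of $E_0$ at $v$}}{pD\sqrt M}\Big).
\]
Let $X$ be the deleted edges, and let the pieces be the remaining trees. Each
tree of $T_0$ lies within the vertex set of a tree of $T$, which gives Item~1.
Item~2 and the first three bounds in Item~3 follow from the claim, which also
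shows that $E_0$ has weight $O(pD^2\sqrt M)$ at a piece $U$. The path of any
other edge leaving $U$ uses one of the at most $3D$ edges of $X$ at $U$. This
gives the last bound.

Now suppose that $\alpha=0$, so that $F$ has degree at most $D$. Take a rooted
tree decomposition whose tree has degree at most 3 and whose bags have size at
most $\kappa=O(1)$. Each vertex $v$ places load $(y(v)+1/M)/(2\kappa)$ on the
highest bag containing it. Apply Claim~\ref{clm:tree} to the decomposition
tree. Let $S$ be the union, over the deleted edges, of the intersection of the
two bags at their ends. Then $|S|=O(y(V(F))+N/M)$. The pieces are the components
of $F-S$ and the single vertices of $S$, and $X$ is a maximal forest on the
pieces. Thus $|X|\le D|S|$. All bags meeting a component $U$ of $F-S$ lie in one
remaining subtree, so $y(U)+|U|/M=O(1)$. Each neighbor of $U$ in $S$ belongs to
the intersection for one of the $O(1)$ deleted edges at that subtree. So $O(D)$
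edges leave $U$, and they weigh $O(p)$.
\end{proof}

\subsection{A local clustering procedure}

\begin{lem}\label{lem:cluster}
For every sufficiently large integer $\Delta$ there is a randomized procedure
that partitions any graph $F$ of degree at most $\Delta$ into connected
\emph{clusters}, with the following properties.
\begin{enumerate}
\item Started at any vertex of a cluster $K$, it finds $K$ in time
$\Delta^{O(1)}$. It reads exactly the adjacency lists of a connected set
$Z(K)\supseteq K$, which does not depend on the starting vertex.
\item $|Z(K)|\le\Delta^{100}$, and each vertex lies in $Z(K)$ for at most
$\Delta^{100}$ clusters $K$.
\item If $F$ is $H$-minor free and has $N$ vertices, the expected number of
edges between clusters is at most $N/\Delta$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $m=\Delta^5$ and $Q=m^9$. Let $\Pi$ be the symmetric transition matrix of
the walk that takes each incident edge with probability $1/(2\Delta)$ and
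otherwise stays put. Let $\mu_i^x$ be its distribution after $i$ steps from
$x$. Set $\nu_0^x=\mu_0^x$, and obtain $\nu_{i+1}^x$ by rounding each entry of
$\nu_i^x\Pi$ down to a multiple of $1/Q$. Thus $\nu_i^x\le\mu_i^x$.

Choose one value $\theta\in\{0,\dots,m-1\}$ uniformly. The vertex $x$ holds the
\emph{tokens} $(z,a)$ for integers $1\le a\le Q\nu_\theta^x(z)$. Each possible
token gets an independent uniform priority in $\{1,\dots,Q^3\}$. The label of
$x$ is its token of least priority, with ties broken by name. Clusters are
maximal connected sets with a common label. A vertex with no token is a cluster
by itself.

To find the label of $x$, read the lists of the union $Z_0(x)$ of the supports
of $\nu_0^x,\dots,\nu_\theta^x$. This set is connected and has size at most
$mQ$. For each $i$ and $z$, symmetry shows that at most $Q$ vertices $x$ have
$\mu_i^x(z)\ge1/Q$. So each vertex lies in at most $mQ$ sets $Z_0(x)$, and each
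cluster has at most $Q$ vertices. A search finds $K$ by reading the union $Z(K)$
of the sets $Z_0(x)$ with $x$ in or adjacent to $K$. Items~1 and~2 follow.

For Item~3, use Corollary~\ref{cor:break} to partition $F$ into sets of size at
most $m^6$ with $O(\Delta N/m^3)$ edges between them. Let $\eta_x$ be the
probability that the walk from $x$ leaves its set within $m$ steps. The uniform
distribution is stationary, so $\eta_x$ has average $O(m^{-2})$. Let $e_i$ be
the average over $x$ of the entropy of $\mu_i^x$, in nats. The entropy of
$\mu_m^x$ is at most $\ln2+6\ln m+\eta_xm\ln(\Delta+1)$, so $e_m\le7\ln m$.
Since $\mu_{i+1}^x=\sum_y\Pi(x,y)\mu_i^y$ and $\Pi$ is doubly stochastic,
\[
e_{i+1}-e_i=\frac1N\sum_{x,y}\Pi(x,y)\,\mathrm{KL}(\mu_i^y\,\|\,\mu_{i+1}^x).
\]
Sum over $i<m$ and apply Pinsker's and Jensen's inequalities. The expectation of
$\sum_{x,y}\Pi(x,y)\|\mu_\theta^y-\mu_{\theta+1}^x\|_1$ is then at most
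$N\sqrt{14\ln m/m}$. As $\Pi(x,x)\ge1/2$, the triangle inequality through
$\mu_{\theta+1}^x$ gives
\begin{equation}\label{eq:tv}
\E\sum_{(x,y)\in E(F)}\|\mu_\theta^x-\mu_\theta^y\|_1
\le2\Delta N\sqrt{14\ln m/m}=o(N/\Delta).
\end{equation}

Let $\delta_x=\|\mu_\theta^x-\nu_\theta^x\|_1$. Compare $\nu_i^x$ with the walk
that is killed on leaving the set containing $x$. Within that set, each
rounding loses mass at most $m^6/Q$. Hence $\delta_x\le\eta_x+m^{-2}$.

Fix $\theta$ and an edge $(x,y)$. Except with probability $2/Q$, the tokens held
by $x$ or $y$ have distinct priorities. In that case the labels differ only if
the least of these tokens, which is uniform among them, is held by just one of
the two. If $\delta_x\le1/2$, there are at least $Q/2$ tokens. So the edge runs
between clusters with probability at most
\[
2/Q+2\big(\|\mu_\theta^x-\mu_\theta^y\|_1+\delta_x+\delta_y\big).
\]
This bound is trivial if $\delta_x>1/2$. Summing over the edges and
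using~\eqref{eq:tv} proves Item~3.
\end{proof}

\subsection{The algorithm}

Let $r$ be the power of two with $d^{c_0}\le r<2d^{c_0}$. The constant $c_0$
depends only on $H$ and is chosen after all other constants. Let
\[
g=(d\log r)^{13},\qquad
\ell=\min\{j:\ r^{(2-\alpha)j}\ge20d/\eps\}.
\]
By taking $c_0$ large we may assume that $r$ is large, and that any given
constant power of $g$ is at most $r$.

The algorithm maintains a partition $\calP_j$ and edge weights $w_j$. An edge
inside a part of $\calP_j$ always has weight $r^{-\alpha j}$. A cut edge of
weight 1 is \emph{heavy}. Heavy edges keep the parts connected to one another,
so that the total weight also bounds the number of open parts. If $\alpha=0$,
all weights equal 1.

In iteration $j$, some open parts are declared \emph{expensive}. The rule for
this is given in Section~\ref{sec:oracle}. For now it may be any rule that
depends only on $G$ and the coins of earlier iterations.

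\begin{alg}\label{alg:global}
Let $\calP_0$ consist of singletons, and let $w_0\equiv1$.
For $j=0,\dots,\ell-1$:
\begin{enumerate}
\item Make each cut edge $e$ a \emph{link}, independently, with probability
$\min\{1,r^3w_j(e)\}$. Let $w'_j(e)=\max\{w_j(e),r^{-3}\}$ for links, and
$w'_j(e)=w_j(e)$ for other edges.

\item Call a part $A$ \emph{overloaded} if $w'_j(\partial A)>14g^2$. An open
part that is neither overloaded nor expensive is \emph{active}. All parts that
are not active pass unchanged to $\calP_{j+1}$.

\item The \emph{link graph} has the active parts as vertices, two being
adjacent if a link joins them. Its degree is at most $14g^2r^3\le r^4$. Cluster
it by Lemma~\ref{lem:cluster} with $\Delta=r^4$.

\item\label{st:atoms} For each active part $A$, apply Lemma~\ref{lem:divide} to
$G[A]$ and a spanning tree of it, with weights $r^{-\alpha j}$, $D=d$ and
$M=r^{2j}$. Take $y(v)$ to be $1/d$ times the $w'_j$-weight of the cut edges at
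$v$. Call the pieces \emph{atoms} and the edges of $X$ \emph{spine edges}. Let
$w''_j$ be 1 on spine edges and equal to $w'_j$ elsewhere.

\item\label{st:merge} For each cluster $K$, contract its atoms to get a graph
$F_K$, adding up the $w''_j$-weights of parallel edges. Let $T_0$ be a maximal
forest among the pairs of atoms joined by an edge of $G$ with $w''_j$-weight 1.
Apply Lemma~\ref{lem:divide} to $F_K$ and $T_0$ with $M=g^2r^2$, and with $p$
and $D$ as in the proof of Lemma~\ref{lem:inv}. Take $y(a)$ to be $1/p$ times
the $w''_j$-weight of the edges that leave $K$ from the atom $a$. The pieces
become parts of $\calP_{j+1}$. For each edge of $X$, \emph{select} one
corresponding edge of $G$.

\item\label{st:weights} A cut edge $e$ of $\calP_{j+1}$ gets weight 1 if it was
selected, or if it was heavy and does not lie inside a cluster. Otherwise
$w_{j+1}(e)=w''_j(e)/r^\alpha$.
\end{enumerate}
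Finally, apply Corollary~\ref{cor:break} to each $A\in\calP_\ell$ with
$M=O((d/\eps)^{1+\alpha})$, so that at most $\eps|A|/(2d)$ vertices are removed.
Output the resulting components, and the removed vertices as singletons.
\end{alg}

All unspecified choices are made by a fixed deterministic rule. If $G$ has an
$H$-minor, a subroutine may overrun its time bound or violate its guarantee. In
Steps~\ref{st:atoms} and~\ref{st:merge} we then keep all parts of that cluster
unchanged, updating their weights as if they were not active. In the final step
we use singletons. The output parts are therefore always connected and of size
$O((d/\eps)^{1+\alpha})$. For the rest of this section, $G$ is $H$-minor free.

Let $W_j$ and $W'_j$ be the total $w_j$-weight and $w'_j$-weight of the cut
edges of $\calP_j$. Let $R_j$ be the $w'_j$-weight of those cut edges that do
not lie inside a cluster. Let $N_j$ and $B_j$ be the numbers of open and of
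expensive parts. Our target for $\E W_j$ is
\[
u_j=dn/r^{2j}.
\]

\begin{lem}\label{lem:inv}
The following hold for every $j$.
\begin{enumerate}
\item The parts of $\calP_j$ are connected and have size at most $g^3r^{2j}$.
All weights $w_j(e)$ lie in $[r^{-\alpha j},1]$. An active part has at most
$g^4/2$ atoms.
\item The heavy edges connect the parts within each component of $G$. In
particular, every open part has a heavy edge, and $N_j\le2W_j$.
\item If $j=0$, or if $A\in\calP_j$ has just been formed from a cluster, then
$w_j(\partial A)\le g^2$. Every part is incident to at most $g^2$ heavy edges.
\item $W_{j+1}\le g^2R_j+O\big((W'_j+n/r^{2j})/(r^2\log r)\big)$.
\end{enumerate}
\end{lem}
\begin{proof}
We use induction on $j$. The statements about $\calP_0$, and the bounds on
individual weights, are immediate.

In Step~\ref{st:atoms}, the weight at each vertex of $G[A]$ is at most
$dr^{-\alpha j}$. By Lemma~\ref{lem:divide}, an atom has $O(dr^{2j})$ vertices
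and $O(d)$ spine edges. Its old cut edges weigh $O(d^2)$, and the other edges
leaving it weigh $O(d^3)$. So the boundary of an atom has $w''_j$-weight at most
some fixed $p=O(d^3)$, with $p\ge1$. The spine edges of $A$ form a tree on its
atoms. Since $w'_j(\partial A)\ge1$, the number of atoms in $A$ is
\begin{equation}\label{eq:atoms}
O\big(d\,(w'_j(\partial A)+|A|/r^{2j})\big),
\end{equation}
which is $O(dg^3)$ and hence at most $g^4/2$.

In Step~\ref{st:merge}, $F_K$ is a minor of $G$ with at most $g^4r^{400}$
vertices. The forest $T_0$ has degree at most $p$, and so does $F_K$ if
$\alpha=0$. Thus Lemma~\ref{lem:divide} applies with $D=O(d^3\log r)$. A new
part has $O(dDg^2r^{2j+2})\le g^3r^{2j+2}$ vertices. On its boundary, the edges
leaving $K$ have new weight $O(Dp)$, and the selected edges $O(D)$. The remaining
edges have new weight $O(pD^2(gr)^\alpha)/r^\alpha$. The total is at most some
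$\sigma=O(pD^2g)$, and the choice of $g$ gives
\begin{equation}\label{eq:sigma}
dD\sigma=O(g^2/\log r).
\end{equation}
In particular $\sigma\le g^2$. An unchanged part keeps the same heavy edges.
This proves Items~1 and~3.

A heavy edge outside the clusters stays heavy. A heavy edge inside a cluster,
or a spine edge, joins two atoms in the same tree of $T_0$. The new parts that
meet this tree are connected by selected edges. This proves Item~2.

For Item~4, consider a cluster $K$ with $N$ atoms. Let $x=w'_j(\partial K)$, and
let $t$ be the number of trees of $T_0$. If $x>0$, then by Item~2 a heavy edge
leaves each tree, and by maximality of $T_0$ it also leaves $K$. So $t\le x$. If
$x=0$, then $t=1$ and at most $2|X|$ of the new parts are open. In both cases
$K$ yields $O(D(x+N/(g^2r^2)))$ open parts. The values $x$ sum to at most
$2R_j$, and by~\eqref{eq:atoms} the values $N$ sum to $O(d(W'_j+n/r^{2j}))$.
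The edges counted by $R_j$ do not gain weight in Step~\ref{st:weights}. Every
other cut edge of $\calP_{j+1}$ is on the boundary of a new part. Hence
\[
W_{j+1}\le R_j+O(D\sigma R_j)
+O\Big(\frac{dD\sigma}{g^2r^2}\,(W'_j+n/r^{2j})\Big),
\]
and Item~4 follows from~\eqref{eq:sigma}.
\end{proof}

Next we show that overloading is negligible. Let $Y_j$ be the sum of
$w'_j(\partial A)^3$ over the overloaded parts $A\in\calP_j$. It is also an
upper bound on the sum of $w'_j(\partial A)$ over these parts.

\begin{lem}\label{lem:over}
If $\E W_i\le u_i$ for all $i\le j$, then $\E Y_j\le2^{-r}u_j$.
\end{lem}
\begin{proof}
If $\alpha=0$, no part is overloaded, by Item~3 of Lemma~\ref{lem:inv}. Let
$\alpha=1$. Condition on the earlier iterations, fix an open part $A$, and put
$x=\max\{w_j(\partial A),2g^2\}$. The number $\xi$ of links at $A$ is a sum of
independent indicators with mean at most $r^3x$, and
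$w'_j(\partial A)\le x+\xi/r^3$.

By the Chernoff bound, $\Pr[\xi\ge i]\le2^{-i}$ for $i\ge6r^3x$. If
$\xi\ge6r^3x$, then $w'_j(\partial A)\le\xi$. So this event contributes at most
$\sum_{i\ge r^3}i^32^{-i}\le2^{-2r}$ to $\E Y_j$.

Otherwise $w'_j(\partial A)\le7x$, and $A$ can be overloaded only if
$w_j(\partial A)>2g^2$. By Item~3, $A$ then passed unchanged from
$\calP_{j-1}$, and $w_j(\partial A)\le g^2+w'_{j-1}(\partial A)/r$. It follows
that $w'_{j-1}(\partial A)>rg^2$. So $A$ was already overloaded, and
$7x\le(14/r)\,w'_{j-1}(\partial A)$. Therefore, with $Y_{-1}=0$,
\[
\E Y_j\le(14/r)^3\,\E Y_{j-1}+2^{-2r}\,\E N_j .
\]
Since $u_{j-1}=r^2u_j$ and $\E N_j\le2u_j$, the lemma follows by induction.
\end{proof}

\begin{thm}\label{thm:global}
Let $G$ be $H$-minor free. Suppose that, for each $j<\ell$,
\begin{equation}\label{eq:few}
\E W_i\le u_i\ \text{ for all }i\le j
\qquad\Longrightarrow\qquad \E B_j\le7u_j/r^4 .
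\end{equation}
Then with probability at least $9/10$, Algorithm~\ref{alg:global} outputs an
$(\eps,O((d/\eps)^{1+\alpha}))$-partition.
\end{thm}
\begin{proof}
We show by induction that $\E W_j\le u_j$. Clearly $W_0\le u_0$. Assume the
bound up to $j$. The edges counted by $R_j$ are of three kinds.
\begin{itemize}
\item Edges at parts that are not active weigh at most $Y_j+14g^2B_j$.
\item If the edges between two parts have $w_j$-weight $x$, then none of them is
a link with probability at most $e^{-r^3x}$. We have $xe^{-r^3x}\le r^{-3}$, and
there are $O(N_j)$ adjacent pairs. So the edges between unlinked pairs have
expected weight $O(\E N_j/r^3)$.
\item In expectation, at most $\E N_j/r^4$ edges of the link graph run between
clusters. Each accounts for weight at most $14g^2$.
\end{itemize}
By Lemma~\ref{lem:over} and~\eqref{eq:few}, $\E R_j=O(u_j/r^3)$. Step~1 adds at
most $w_j(e)$ to the expected weight of $e$, so $\E W'_j\le2u_j$. Item~4 of
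Lemma~\ref{lem:inv} now gives
\[
\E W_{j+1}=O\Big(\frac{g^2}{r^3}+\frac1{r^2\log r}\Big)u_j
\le\frac{u_j}{r^2}=u_{j+1}.
\]

Every weight is at least $r^{-\alpha\ell}$ at the end. So the expected number of
cut edges of $\calP_\ell$ is at most $r^{\alpha\ell}u_\ell\le\eps n/20$. By
Markov's inequality, it is at most $\eps n/2$ with probability at least $9/10$.
The final step cuts at most $\eps n/2$ further edges.
\end{proof}

\section{The Partition Oracle}\label{sec:oracle}

We now emulate Algorithm~\ref{alg:global} locally and prove the main theorem.

\begin{thm}\label{thm:main}
For every graph $H$ there is a constant $c$ such that the following holds for
all $d\ge2$ and $\eps\in(0,1]$. Let $\alpha=0$ if $H$ is planar and $\alpha=1$
otherwise. There is an $(\eps,O((d/\eps)^{1+\alpha}))$-partition oracle for
$H$-minor free graphs of degree at most $d$ that makes at most
\[
d^{\,c}/\eps^{1+\alpha}
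\]
queries to the graph in each call, for every input and every outcome of the
coins. A sequence of $q$ calls takes time
$q\log(2q)\cdot d^{\,c}\eps^{-1-\alpha}\log^{O(1)}(2/\eps)$.
\end{thm}

\subsection{The local procedure}

The procedure $\Part(v,j)$ returns the part $A\in\calP_j$ that contains $v$,
together with the edges incident to its vertices and their weights $w_j$. When
it returns, we say that it \emph{produces the record} $(A,j)$. The \emph{cost}
of this record is 1 if $j=0$, and $r^{2j}/\ell$ otherwise. The costs of records
with $j\ge1$ are needed only for the bound on the running time.

The \emph{trace} of a call is the set of records produced by it and by all
calls nested in it. A record counts once, however often it is produced. A
\emph{capped} call to $\Part(v,j)$ is aborted just before its trace would come
to cost more than $br^{2j}$. Here $b$ is a power of $r$ that is fixed
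in~\eqref{eq:const}. We shall see that the trace of an uncapped call depends only
on the record $(A,j)$ it returns, and we denote this trace by $\Tr(A,j)$. An
open part $A\in\calP_j$ is \emph{expensive} if $\Tr(A,j)$ costs more than
$br^{2j}$. Equivalently, capped calls at its vertices are aborted.

The call $\Part(v,0)$ reads the incidence list of $v$. The call $\Part(v,j+1)$
does the following.
\begin{enumerate}
\item Call $\Part(v,j)$ without a cap, obtaining $A$. Its trace and the coins on
$\partial A$ determine whether $A$ is active. If it is not, return $A$ with the
updated weights.
\item Run the procedure of Lemma~\ref{lem:cluster} on the link graph from $A$.
To read the adjacency list of an active part, make a capped call to $\Part(y,j)$
for the far endpoint $y$ of each of its links. If this call is aborted, the
neighbor is expensive. Otherwise we learn the neighbor and whether it is
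overloaded.
\item For the cluster $K$ so found, carry out
Steps~\ref{st:atoms}--\ref{st:weights} of Algorithm~\ref{alg:global}, and return
the new part that contains $v$. This needs no further queries.
\end{enumerate}
A part is named by its least vertex, and the coins of Lemma~\ref{lem:cluster}
are indexed by these names and by $j$. The oracle calls $\Part(v,\ell)$ and
applies the final step of Algorithm~\ref{alg:global} to the result.

We check by induction that $\Tr$ is well defined. For a part that is not active
this is clear. Otherwise, the set of capped calls in Step~2 depends only on $K$,
because $Z(K)$ does. If $K$ has more than one part, then one of these calls
reaches $A$ and completes, so Step~1 adds nothing more to the trace. If $K$ has
one part, then it determines $A$. Thus the oracle answers according to
Algorithm~\ref{alg:global}, with a rule for expensive parts that depends only on
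the coins of earlier iterations.

\subsection{Few parts are expensive}

Define \emph{arcs} between records as follows. If $A'\in\calP_{j+1}$ comes from a
cluster $K$, there is an arc from $(A',j+1)$ to $(A,j)$ for every $A$ that is in
$Z(K)$ or is linked to a part in $Z(K)$. If $A'$ was not active, there is a
single arc from $(A',j+1)$ to $(A',j)$. An aborted call is an initial segment of
the uncapped call. Hence the trace of a record consists of the record itself
and a subset of the traces of the heads of its arcs.

The \emph{parent} of $A\in\calP_j$ is the part of $\calP_{j+1}$ that contains the
least vertex of $A$. Fix a level $J$. For $j\le J$, the \emph{ancestor} of
$(A,j)$ is the part of $\calP_J$ reached by repeatedly taking parents. An arc has
\emph{depth} $s$ if its head is at level $J-s$.

\begin{lem}\label{lem:arcs}
There is a power $C$ of $r$, whose exponent is an absolute constant independent
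of $b$, for which the following hold. Item~1 holds for every $G$, and the others
for $H$-minor free $G$.
\begin{enumerate}
\item $\Tr(A,j)$ costs at most $Cbr^{2j}$.
\item If $A$ is open, at most $Cw'_j(\partial A)$ arcs enter $(A,j)$. If $A$ is
also not overloaded, at most $C$ arcs enter it.
\item Each arc of depth $s\ge1$ can be given a \emph{route}: a walk in
$G/\calP_J$, of length at most $Cg^{4s}$, from the ancestor of its tail to the
ancestor of its head. The routes of depth $s$ together traverse each cut edge
$f$ at most $Cr^{3s/2}w_J(f)$ times.
\end{enumerate}
\end{lem}
\begin{proof}
Consider a call at level $j+1$. If its part at level $j$ is active, its trace
consists of one record of cost at most $r^{2j+2}$ and at most $r^{404}+1$ traces
of cost at most $br^{2j}$ each. Otherwise it adds one record to the previous
trace. Item~1 follows by induction.

A part $A$ has at most $r^3w'_j(\partial A)$ links, and $w'_j(\partial A)\ge1$ if
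it is open. Each part lies in at most $r^{400}$ sets $Z(K)$, and each cluster
yields at most $g^4r^{400}$ new parts. This proves Item~2.

For Item~3, regard a part that is not active as a single atom. Call the atom
containing the least vertex of a part its \emph{root}. Consider an arc from
$(A',j+1)$ to $(A,j)$. If $A'$ was not active, give the arc the empty walk.
Otherwise, since $Z(K)$ is connected, there is a simple path of atoms from an
atom of $A'$ to the root of $A$ that uses only links and spine edges and stays
in the parts of $Z(K)\cup\{A\}$. Dropping the edges that are not cut in
$\calP_{j+1}$ gives a walk of length at most $C$ from $A'$ to the parent of $A$.

Each edge $f$ of this walk has $w_{j+1}(f)\ge r^{-4}$. It also has an endpoint in
an active part that is in $Z(K)$ or is linked to a part of $Z(K)$. At most
$2(r^4+1)r^{400}$ clusters $K$ are related to $f$ in this way, and each gives
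rise to $r^{O(1)}$ arcs, with an absolute exponent. So these walks traverse $f$
at most $Cw_{j+1}(f)$ times.

Next we lift walks from $G/\calP_i$ to $G/\calP_{i+1}$. Replace each cut edge $e$
of $\calP_i$ by the path that starts at the root of one of its two parts,
follows spine edges to $e$, crosses $e$, and follows spine edges to the other
root. Drop the edges that are not cut in $\calP_{i+1}$. The lifted walk joins the
parents of the original ends, and it is at most $g^4$ times as long.

Suppose that a family of walks traverses each $e$ at most $\gamma w_i(e)$ times.
The lifted family traverses an old cut edge $f$ at most
$\gamma w_i(f)\le\gamma r\,w_{i+1}(f)$ times. It traverses a spine edge $f$ of an
active part $A$ at most $\gamma w_i(\partial A)\le14g^2\gamma$ times, and
$w_{i+1}(f)\ge1/r$. It uses no other edges. So lifting multiplies $\gamma$ by at
most $14g^2r\le r^{3/2}$. Lifting $s-1$ times gives the routes.
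\end{proof}

The point of Item~3 is that $3/2<2$. The number of nonempty routes grows more
slowly with the depth than the budget of a call shrinks.

We now fix the remaining parameters, in this order:
\begin{equation}\label{eq:const}
\begin{gathered}
\rho=Cr,\qquad \omega=\rho^h,\qquad r^{s_0/2}=C^2\omega^2r^5,\qquad
L=\omega C^{s_0}r^{2s_0+5},\\
r^{s_1/2}=C^2\omega Lr^4,\qquad b=\omega Lr^4 .
\end{gathered}
\end{equation}
The integers $s_0<s_1$, and the exponents of all these powers of $r$, depend only
on $h$. We may therefore take $c_0$ so large that $s_1g^{4s_1}\le r$.

\begin{lem}\label{lem:expensive}
Let $G$ be $H$-minor free and let $J<\ell$. Let $S_J$ be the total cost of the
records $(A,j)$ with $j\le J$ and $A$ open, and let
$\overline Y=\sum_{s=0}^{\min\{s_0,J\}}Y_{J-s}$. For every outcome of the coins,
\[
B_J\le\frac{3W_J}{r^4}+\frac{S_J}{r^{2J+4}}+r^{O(1)}\,\overline Y .
\]
\end{lem}
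\begin{proof}
A component of $G$ that becomes a single part remains one. Discard the
components that are parts of $\calP_J$, so that all remaining parts at levels up
to $J$ are open. Apply Corollary~\ref{cor:hubs} to $G/\calP_J$ with $\rho$ and
$L$. There are at most $2\omega W_J/L$ hubs, and a hub that is not overloaded has
boundary weight at most $14g^2$. So both the number of hubs and the $w_J$-weight
of the cut edges at hubs are at most
\[
\beta=r\omega W_J/L+Y_J .
\]
Call an arc of depth $s$ \emph{blocked} if one of the following holds:
\begin{enumerate}
\item[(i)] $s\le s_0$ and the part at its head is overloaded;
\item[(ii)] $s\le s_1$ and its route uses an edge at a hub;
\item[(iii)] $s>s_1$ and its route is nonempty.
\end{enumerate}
By Lemma~\ref{lem:arcs}, the numbers of arcs of depth $s$ of these three kinds
are at most $CY_{J-s}$, $Cr^{3s/2}\beta$ and $Cr^{3s/2}W_J$, respectively.

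Call $A\in\calP_J$ \emph{exceptional} if it is a hub, or if some path of arcs from
$(A,J)$ contains a blocked arc of depth at most $s_0$. In the second case,
consider the first blocked arc on the path, and let $s$ be its depth. The $s-1$
arcs before it have heads that are not overloaded. Walking backwards, we see
that each blocked arc of depth $s$ arises in this way for at most $C^{s-1}$ parts
$A$. The number of exceptional parts is therefore at most
\begin{equation}\label{eq:exc}
\beta+\sum_{s=1}^{\min\{s_0,J\}}C^s\big(r^{3s/2}\beta+Y_{J-s}\big)
\le C^{s_0}r^{2s_0}\beta+C^{s_0}\overline Y
\le\frac{W_J}{r^4}+r^{O(1)}\overline Y .
\end{equation}

Let $A$ be a part that is not exceptional. Let $\mathcal B(A)$ be the ball of
radius $\rho$ around $A$ in $G/\calP_J$ with the hubs removed. Along a path of
unblocked arcs from $(A,J)$, the routes avoid the hubs and have total length at
most $s_1Cg^{4s_1}\le\rho$. So every record on such a path has its ancestor in
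$\mathcal B(A)$. Consequently, $\Tr(A,J)$ is contained in the union of
\begin{itemize}
\item the records whose ancestor is in $\mathcal B(A)$, and
\item the traces of the heads of the blocked arcs of depth greater than $s_0$
whose tail has its ancestor in $\mathcal B(A)$.
\end{itemize}
Each part lies in at most $\omega L$ of the balls. The head of an arc of depth
$s$ has a trace of cost at most $Cbr^{2(J-s)}$. Also
$\sum_{s>i}r^{-s/2}\le r^{-i/2}$. Hence the traces of the parts that are not
exceptional have total cost at most
\[
\omega L\Big(S_J+C^2br^{2J}\big(r^{-s_0/2}\beta+r^{-s_1/2}W_J\big)\Big).
\]
An expensive part contributes more than $br^{2J}$ to this total. Dividing, and
substituting~\eqref{eq:const}, we find that at most
$S_J/r^{2J+4}+2W_J/r^4+r^{O(1)}Y_J$ of these parts are expensive.
Adding~\eqref{eq:exc} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

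\paragraph{Correctness.}
By Theorem~\ref{thm:global}, it suffices to verify~\eqref{eq:few}. Suppose that
$\E W_i\le u_i$ for all $i\le J$. Then
\[
\E S_J\le n+\sum_{j=1}^J2u_jr^{2j}/\ell\le3dn=3r^{2J}u_J .
\]
Lemma~\ref{lem:over} gives $\E\overline Y\le r^{O(1)}2^{-r}u_J$. Since $r$ is
large, Lemma~\ref{lem:expensive} gives $\E B_J\le7u_J/r^4$.

\paragraph{Query complexity.}
The graph is queried only to produce records at level 0. By
Lemma~\ref{lem:arcs}, the trace of $\Part(v,\ell)$ costs at most
$\tau=Cbr^{2\ell}$, so at most $d\tau$ distinct queries are made. By the choice
of $\ell$, we have $r^{2\ell}\le r^2(20d/\eps)^{1+\alpha}$. As $r$, $C$ and $b$
are all $d^{O(1)}$, it follows that $d\tau\le d^{O(1)}/\eps^{1+\alpha}$.

\paragraph{Running time.}
When a capped call completes or is aborted by its own cap, store its outcome and
its trace, listed in order of first production. If the call is repeated, replay
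the list instead of executing it.

At most $\ell\tau/r^{2j}$ records of level $j$ are produced. Every capped call
follows a link of an active part whose record has been produced. So there are
at most $U_j=r^4\ell\tau/r^{2j}$ distinct capped calls at level $j$. An execution
of such a call either ends and is stored, or is interrupted because an enclosing
call is aborted and stored. An abort interrupts at most one execution at each
lower level. Thus there are at most $\sum_{i\ge j}U_i$ capped executions at level
$j$. Each execution at level $j+1$ also starts one uncapped execution at level
$j$. In all, there are $O(U_j)$ executions at level $j$.

Apart from nested executions, one execution at level $j$ handles $r^{O(1)}$ parts
of size at most $g^3r^{2j}$, using subroutines that run in nearly linear time. It
also replays $r^{O(1)}$ lists of at most $\ell br^{2j}$ records. Each record is
entered in a search tree for each of the at most $\ell+1$ running calls. The
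total time is therefore $r^{O(1)}\tau\log^{O(1)}\tau$. As in~\cite{LR13}, coins
are tossed when first needed and kept in a balanced search tree, which costs a
further factor $O(\log 2q)$ over $q$ calls. \qed

\subsection{Matching lower bounds}

\begin{prop}\label{prop:lower}
Let $d\ge4$. For any $k$, an $(\eps,k)$-partition oracle for $H$-minor free graphs
needs $\Omega(1/\eps^2)$ queries in the worst case if $H$ is not planar, and
$\Omega(1/\eps)$ queries if $H$ is not a disjoint union of paths.
\end{prop}
\begin{proof}
If $H$ is not planar, take an $m\times m$ grid with $m>1/\eps^2$. A set $U$ with
$|U|<m$ meets at least $2\sqrt{|U|}$ rows and columns in total, and each of them
contains an edge of $\partial U$. If all parts were smaller than $1/\eps^2$,
there would be at least $\sum_U\sqrt{|U|}>\eps n$ cut edges. So every
$(\eps,k)$-partition has a part of size at least $1/\eps^2$.

If $H$ is not a disjoint union of paths, take a path with $n\ge1/\eps$ vertices.
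An $(\eps,k)$-partition has at most $2\eps n$ parts, so one of them has size at
least $1/(2\eps)$.

In either case, fix coins for which the oracle's partition is an
$(\eps,k)$-partition, and make the first call at a vertex of the large part.
Suppose that the oracle makes $x$ queries. Deleting all edges that are not
incident to a queried vertex does not change its answer, and the answer must
still be connected. So the answer has at most $5x+1$ vertices.
\end{proof}

If $H$ is a disjoint union of paths, an $H$-minor free graph has no path on
$|V(H)|$ vertices, so its components have at most $d^{|V(H)|}$ vertices. The
oracle can then return the component of $v$, or $\{v\}$ if that component is
larger. This completes the classification stated in the introduction.

\section{Applications}\label{sec:app}

We record what the reductions of Hassidim et al.~\cite{HKNO09} give when combined
with Theorem~\ref{thm:main}. We do not claim that these bounds are optimal.

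\begin{itemize}
\item Let $\mathcal C$ be a minor-closed class that excludes $H$ and is closed
under disjoint unions. Then membership in $\mathcal C$ can be tested with
$d^{O(1)}/\eps^{2+\alpha}$ queries. For planarity this is $d^{O(1)}/\eps^3$, and
for outerplanarity it is $d^{O(1)}/\eps^2$.

Run the oracle with parameter $\eps/10$ on $O(d/\eps)$ random vertices. Reject
if a returned part induces a graph outside $\mathcal C$, or if the sampled
vertices have on average more than $\eps/2$ cut edges. By the Chernoff bound, a
graph in $\mathcal C$ is accepted with probability at least $2/3$. Suppose
instead that more than $\eps n$ edges must be removed to put $G$ in
$\mathcal C$. Then either more than $\eps n/2$ edges are cut, or the parts
outside $\mathcal C$ contain at least $\eps n/d$ vertices. In both cases the
tester rejects with probability at least $2/3$.

\item Under the promise that $G$ is $H$-minor free, the sizes of a minimum vertex
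cover, a maximum independent set and a minimum dominating set can be estimated
to within $\eps n$ using $d^{O(1)}/\eps^2$ calls to an oracle with parameter
$\eps/d^{O(1)}$~\cite{HKNO09}. These estimates therefore take
$d^{O(1)}/\eps^{3+\alpha}$ queries.
\end{itemize}

\end{document}
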